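# The existence of von Neumann–Morgenstern stable sets is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deng and Papadimitriou (1994) raised the question of whether one can decide if a cooperative game has a von Neumann–Morgenstern stable set. We prove that the problem is undecidable, and in fact $\Sigma^1_1$-complete. This holds for a fixed number of players, and for linear bottleneck games, in which a core outcome always exists and can be found in polynomial time. For all large $n$, the set of $n$-player games that have a stable set is not even Borel. The main step is a universality theorem: every coalitional dominance relation on a finite union of rational polytopes is reproduced by a transferable-utility game, with a bijection between stable sets.

## 1. Introduction

A *game* on a finite player set $N$ is a function $v:2^N\to\mathbb R$ with $v(\emptyset)=0$. Write $x(S)=\sum_{i\in S}x_i$. The *imputations* form the set
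$$I(v)=\{x\in\mathbb R^N: x(N)=v(N),\ x_i\ge v(\{i\})\text{ for all }i\}.$$
An imputation $x$ *dominates* $y$ if some nonempty $S$ has $x(S)\le v(S)$ and $x_i>y_i$ for all $i\in S$. A set $V\subseteq I(v)$ is *stable* if no member of $V$ dominates another, and every imputation outside $V$ is dominated by a member of $V$. This is the original solution concept of von Neumann and Morgenstern [19].

### Previous results

Stable sets exist in special classes, such as convex games [17] and assignment games [13]. Lucas [11] found a ten-player game without one. Shapley and Shubik [18] turned it into a market game, and Lucas and Rabie [12] gave an example whose core is also empty. Shapley [16] showed that a particular stable set can contain an arbitrary closed set as a separate part. His result does not force all stable sets of a game to be complicated.

Deng and Papadimitriou [3] began the systematic study of the complexity of cooperative solution concepts. They pointed out that the existence of a stable set "may not even be decidable". The basic problems for the core, kernel and bargaining set have since been classified within the polynomial hierarchy [6]. Grabisch and Sudhölter [5] gave a finite test for whether the core itself is a stable set. To my knowledge, the decidability question has remained open.

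Zick, Chalkiadakis, Elkind and Markakis [20] chart the tractability frontier of stability when players divide their resources among overlapping coalitions. Their strongest positive result concerns *linear bottleneck games*. We use only unit weights and abbreviate this case to LBG. An LBG is given by a family of distinct nonempty sets $T\subseteq N$, called *tasks*, with values $\pi_T\ge0$. All singletons are tasks. The worth of a coalition is
$$v(S)=\max\Big\{\sum_{T\subseteq S}\lambda_T\pi_T:\ \lambda\ge0,\ \sum_{T\ni i}\lambda_T\le1\text{ for all } i\Big\}.\tag{1}$$
In an LBG, linear programming finds a core outcome, even under very lenient reactions to deviation [20, Section 7]. LBGs are linear production games [14], so they are superadditive and totally balanced. We show that for stable sets they are as hard as arbitrary games.

### New results

An *arithmetical formula* is a first-order formula of arithmetic that may have free set variables. A set of integers is $\Sigma^1_1$ if it has the form $\{e:\exists X\subseteq\mathbb N\ \varphi(X,e)\}$ with $\varphi$ arithmetical. Completeness refers to computable many-one reductions. A $\Sigma^1_1$-complete problem is undecidable even with an oracle for all of first-order arithmetic.

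A *one-parameter family* $(v_t)_{t\in[0,1]}$ is a family of LBGs with the same players and tasks. All task values are rational constants except two, which are affine functions of $t$ with rational coefficients.

**Theorem 1.** There is an integer $n_0$ such that for every $n\ge n_0$:

1. Deciding whether an $n$-player game, given by its table of rational values, has a stable set is $\Sigma^1_1$-complete.
2. The set of real $n$-player games that have a stable set is a complete analytic subset of $\mathbb R^{2^n-1}$. In particular, it is not Borel.

Both lower bounds hold within a single one-parameter family.

The Bondareva–Shapley theorem characterizes the $n$-player games with nonempty core by finitely many linear inequalities. Part 2 rules out any analogue for stable sets, even one that uses countable Boolean combinations of inequalities between continuous functions.

Theorem 1 follows from a stronger statement, which prescribes all stable sets of a game. For non-dyadic $t\in(0,1)$, let $Y_t$ be the set of positions of the 1s in its binary expansion, so that $t=\sum_{\ell\in Y_t}2^{-\ell}$.

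**Theorem 2.** From an arithmetical formula $\varphi(X,Y)$ one can compute a one-parameter family $(v_t)$ with the following property. For each non-dyadic $t\in(0,1)$ there is a bijection $X\mapsto V_X$ from $\{X\subseteq\mathbb N:\varphi(X,Y_t)\}$ onto the stable sets of $v_t$. If $t$ is also rational, one can compute rational imputations $p_0,p_1,\dots$ such that $\ell\in X\iff p_\ell\in V_X$.

The game-theoretic heart of the paper is the next theorem. Let $K\subseteq\mathbb R^d$, and let $\mathcal S$ be a family of nonempty subsets of $[d]=\{1,\dots,d\}$. The digraph $(K,\mathcal S)$ has vertex set $K$, with an arc $w\to w'$ when some $S\in\mathcal S$ has $w_i>w'_i$ for all $i\in S$. Stable sets of a digraph (its *kernels*) are defined as above, with arcs as domination.

**Theorem 3 (universality).** Let $K\subseteq\mathbb R^d$ be a finite union of rational polytopes, and let $\mathcal S$ be as above.

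1. One can compute a rational LBG $v$ whose stable sets $V$ are in bijection with the stable sets $W$ of $(K,\mathcal S)$. There is a map $\sigma:K\to I(v)$ such that $w\in W\iff\sigma(w)\in V$. It takes rational points computably to rational points.
2. One can compute a one-parameter family $(v_t)$ such that, for every $t\in[0,1]$, the same correspondence holds between $v_t$ and $(K_t,\mathcal S)$, where $K_t=\{w\in K:w_1=t\}$.

**Corollary 4.** Each of the following properties holds for some rational LBG.

- (a) It has exactly one stable set, and membership of rational imputations in that set is undecidable.
- (b) It has stable sets, but none of them has a decidable, or even hyperarithmetical, set of rational points.
- (c) Deciding whether a given rational imputation lies in some stable set is $\Sigma^1_1$-complete.
- (d) The existence of a stable set is neither provable nor refutable in ZFC, provided ZFC is consistent.

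### Ideas used from earlier work

Lucas's example [11] uses complementary pairs of players to confine stable sets to a cube. It also uses the boundary of that cube to shield points from domination by the core. We use both ideas. Lemma 6 is essentially an observation of Shapley and Shubik [18].

Guessing with 2-cycles and testing with triangles is standard for digraph kernels and goes back to Chvátal [2]. Kernel existence for computable digraphs is known to be $\Sigma^1_1$-complete [1]. The difficulty here is that a game has finitely many parameters and a rigid form of domination, and its whole imputation simplex must be accounted for.

## 2. Two elementary lemmas

A set $V$ of vertices of a digraph is stable exactly when, for every vertex $y$,
$$y\in V\iff\text{no }x\in V\text{ has }x\to y.\tag{2}$$

**Lemma 5.**

- (a) Let $C\subseteq\Omega'\subseteq\Omega$, where $\Omega$ is a digraph. Suppose no vertex of $C$ is dominated, and every vertex outside $\Omega'$ is dominated by a vertex of $C$. Then $\Omega$ and its induced subgraph $\Omega'$ have the same stable sets.
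- (b) Let $f:\Omega\to\Omega'$ be a surjection between digraphs with $x\to y\iff f(x)\to f(y)$. Then $W\mapsto f^{-1}(W)$ is a bijection from the stable sets of $\Omega'$ to those of $\Omega$.

*Proof.* (a) A stable set of either digraph contains $C$. Hence a stable set of $\Omega$ lies in $\Omega'$, and a stable set of $\Omega'$ dominates all of $\Omega\setminus\Omega'$.

(b) By (2), membership of $y$ in a stable set depends only on $f(y)$. Condition (2) for $f^{-1}(W)$ is then equivalent to condition (2) for $W$. ∎

**Lemma 6.** In an LBG, $x$ dominates $y$ if and only if some *task* $T$ has $x(T)\le\pi_T$ and $x_i>y_i$ for all $i\in T$.

*Proof.* The condition is sufficient because $\pi_T\le v(T)$. Conversely, let $x$ dominate $y$ through $S$, and let $\lambda$ be optimal in (1). Since $y\ge0$, we have $v(S)\ge x(S)>0$, so $\lambda\neq0$. Since $x\ge0$,
$$\sum_{T\subseteq S}\lambda_Tx(T)\le x(S)\le\sum_{T\subseteq S}\lambda_T\pi_T.$$
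So some task $T\subseteq S$ has $x(T)\le\pi_T$. ∎

## 3. Rules on a cube

Let $J$ be a finite set of variables and $B=[0,1]^J$. A *rule* is an inequality $a\cdot y\ge c$, where $c\in\mathbb R$ and $a\in\mathbb Z^J$ has at least two nonzero entries. The rule *involves* $j$ if $a_j\ne0$. For $x,y\in B$, we say that $x$ *dominates $y$ through the rule* if
$$a\cdot x\le c\qquad\text{and}\qquad a_j(x_j-y_j)>0\ \text{ whenever }a_j\ne0.\tag{3}$$
A finite list of rules with distinct vectors $a$ thus makes $B$ a digraph. Let $C$ be the set of points of $B$ that satisfy every rule. Points of $C$ are undominated, because (3) implies $a\cdot y<c$.

**Lemma 7.** Suppose that for every $j\in J$ and $\tau\in[0,1]$, some $x\in C$ has $x_j=\tau$. Then there are an LBG $v$ and an affine injection $\iota:B\to I(v)$ such that the stable sets of $v$ are exactly the images of the stable sets of $B$. The players, the tasks and $\iota$ depend only on $J$ and the vectors $a$.

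*Proof.* Let $L\ge1$ be an integer bounding all $|a_j|$. For each variable $j$, create players $j^+_1,\dots,j^+_L$ and $j^-_1,\dots,j^-_L$. There are three kinds of tasks.

- Each singleton has value $0$.
- Each *pair task* $\{j^+_k,j^-_l\}$, for $1\le k,l\le L$, has value $1$.
- Each rule has a task $T$ consisting of the first $a_j$ players $j^+$ for every $a_j>0$, and the first $|a_j|$ players $j^-$ for every $a_j<0$. Its value is $\max(0,c+\nu)$, where $\nu=\sum_{a_j<0}|a_j|$.

Let $\iota(x)$ pay $x_j$ to every $j_k^+$ and $1-x_j$ to every $j^-_k$. Then $\iota(x)$ pays $a\cdot x+\nu$ in total to the task of a rule.

The pair tasks contain a perfect matching, so $v(N)\ge L|J|$. For $x\in C$, the nonnegative vector $\iota(x)$ has total $L|J|$ and pays every task at least its value. Hence $v(N)=L|J|$ and $\iota(B)\subseteq I(v)$. By Lemma 6, the points of $\iota(C)$ are undominated.

Suppose an imputation $y$ pays every pair task at least $1$. Each pair task belongs to a perfect matching of pair tasks, and $y(N)\le L|J|$. So each pair task receives exactly $1$, which forces $y\in\iota(B)$.

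Therefore every imputation $y\notin\iota(B)$ has $y_{j_k^+}+y_{j_l^-}<1$ for some $j,k,l$. Choose $\tau$ strictly between $y_{j^+_k}$ and $1-y_{j^-_l}$, and choose $x\in C$ with $x_j=\tau$. Then $\iota(x)$ dominates $y$. By Lemma 5(a), $I(v)$ and $\iota(B)$ have the same stable sets.

Within $\iota(B)$, pair tasks give no domination, since their total payoff is constant. Tasks of value $0$ never give domination. The task of a rule gives exactly the relation (3); if $c+\nu<0$, both relations are empty. By Lemma 6, $\iota$ is a digraph isomorphism onto $\iota(B)$. ∎

**Padding.** We may add any number of players whose only task is a singleton of value $0$, and let $\iota$ pay them $0$. The proof is unchanged, because an imputation that pays every pair task at least $1$ leaves them nothing.

## 4. Proof of the universality theorem

We construct rules for which the points not dominated by $C$ fall into two parts. One part consists of isolated vertices. The other projects onto $K$ and carries exactly the desired dominance relation.

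Say that $y\in B$ *escapes* an inequality $a\cdot y\ge c$ if at least one of the following holds:

- $y$ satisfies the inequality;
- $y_j=1$ for some $j$ with $a_j>0$;
- $y_j=0$ for some $j$ with $a_j<0$.

By (3), a point that escapes a rule cannot be dominated through it. Escaping is a disjunctive condition, which lets us describe nonconvex sets.

### 4.1 Describing $K$

By distributivity, write
$$K=\bigcap_{\alpha}\ \bigcup_{\beta\in E_\alpha}\{w:a_\beta\cdot w\ge c_\beta\},\tag{4}$$
with finitely many disjoint, finite, nonempty index sets $E_\alpha$, vectors $a_\beta\in\mathbb Z^d$, and $c_\beta\in\mathbb Q$. Let $R$ be the total number of indices $\alpha$ and $\beta$. Choose $m\ge3$ with
$$\binom m2\ge 2dm+2d+R+2,$$
and put $\eta=1/(8dm)$.

Choose an increasing rational affine map $\rho:\mathbb R\to\mathbb R$ that sends $[0,1]$, and all coordinates of points of $K$, into $[\eta,2\eta]$. Apply $\rho$ to every coordinate. This preserves the digraph and changes only the numbers $c_\beta$ in (4). So we may assume $K\subseteq[\eta,2\eta]^d$.

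The variables are:

- $w_i$ for $i\in[d]$;
- *copies* $u_{i,g}$ for $i\in[d]$ and $g\in\mathbb Z_m$;
- *switches* $s_\beta$, one for each $\beta$;
- *guards* $b_g$ for $g\in\mathbb Z_m$.

The following inequalities are called *constraints*. They are not themselves rules, and they involve no guards.

- **(C1)** $w_i\ge\eta$ and $-w_i\ge-2\eta$, for each $i$.
- **(C2)** $u_{i,g}-w_i\ge0$ and $w_i-u_{i,g}\ge0$, for each $i,g$.
- **(C3)** $M_0s_\beta+a_\beta\cdot w\ge c_\beta$, for each $\beta$. Here $M_0$ is a positive integer so large that the inequality holds on $B$ whenever $s_\beta=1$.
- **(C4)** $-\sum_{\beta\in E_\alpha}s_\beta\ge0$, for each $\alpha$.

Let $U_0$ be the set of points of $B$ that escape every constraint and have all guards equal to $0$.

**Claim 1.** On $U_0$ we have $u_{i,g}=w_i$ for all $i,g$. The projection of $U_0$ to the $w$-coordinates is exactly $K$.

*Proof.* For each inequality in (C1) and (C2), escaping it is equivalent to satisfying it. For example, either of $u_{i,g}=1$ and $w_i=0$ implies $u_{i,g}\ge w_i$. So on $U_0$ we have $u_{i,g}=w_i\in[\eta,2\eta]\subset(0,1)$.

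Given this and the choice of $M_0$, escaping (C3) is also equivalent to satisfying it. Escaping (C4) means exactly that $s_\beta=0$ for at least one $\beta\in E_\alpha$. For that $\beta$, (C3) gives $a_\beta\cdot w\ge c_\beta$. Hence $w\in K$.

Conversely, let $w\in K$. Set $u_{i,g}=w_i$ and $b_g=0$. Set $s_\beta=0$ if $a_\beta\cdot w\ge c_\beta$, and $s_\beta=1$ otherwise. The resulting point $\hat w$ lies in $U_0$. ∎

### 4.2 The rules

There are $2dm+2d+R$ constraints, so we can assign a different two-element set $\{g,g'\}\subseteq\mathbb Z_m$ to each. The rules are as follows.

**Type I.** For each constraint $a\cdot y\ge c$, with assigned set $\{g,g'\}$:
$$M(b_g+b_{g'})+a\cdot y\ge c.$$
Here $M$ is a positive integer so large that the rule holds on $B$ whenever $b_g=1$ or $b_{g'}=1$. The *key* of this rule is $\{b_g,b_{g'}\}$.

**Type II.** For each $i\in[d]$ and $g\in\mathbb Z_m$:
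$$2u_{i,g}+2u_{i,g+1}-b_g\ge1.$$
The *key* of this rule is $\{u_{i,g},u_{i,g+1}\}$.

**Type III.** For each $S\in\mathcal S$:
$$\sum_{i\in S}\sum_{g\in\mathbb Z_m}u_{i,g}\ge\tfrac14.$$

A rule of type I or II holds whenever one of its key variables equals $1$.

**Claim 2.** Let $r$ be a rule of type I or II. If $x\in B$ satisfies $r$ and equals $1$ on every variable not involved in $r$, then $x\in C$. Also, every point with at most one coordinate different from $1$ lies in $C$.

*Proof.* The keys are pairwise distinct; for type II this uses $m\ge3$. A type I rule involves exactly two guards and at most one copy. A type II rule involves exactly two copies and one guard. So $r$ does not involve both key variables of any other rule. Every other rule of type I or II therefore has a key variable equal to $1$ at $x$.

A type III rule involves at least three copies, and $r$ involves at most two of them. So one of them equals $1$, and that rule holds too.

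For the second statement, every key, and every sum of type III, contains a variable equal to $1$. ∎

In particular, Lemma 7 applies. Let $U$ be the set of points that escape all rules of types I and II. Then $C\subseteq U$.

**Claim 3.** Every $y\in B\setminus U$ is dominated by a point of $C$.

*Proof.* Let $r$ be a rule $a\cdot y\ge c$ of type I or II that $y$ does not escape. Define $y^*$ by $y_j^*=0$ if $a_j<0$, and $y^*_j=1$ otherwise. The key variables of $r$ equal $1$ at $y^*$, so $a\cdot y<c\le a\cdot y^*$. Since $y$ does not escape $r$, we also have $a_j(y^*_j-y_j)>0$ whenever $a_j\ne0$.

Choose $\theta\in(0,1]$ so that $x=y+\theta(y^*-y)$ has $a\cdot x=c$. Then reset to $1$ every coordinate of $x$ not involved in $r$. The resulting point dominates $y$ through $r$, and it lies in $C$ by Claim 2. ∎

By Lemma 5(a), $B$ and $U$ have the same stable sets. Within $U$, only type III rules can give domination.

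### 4.3 The digraph on $U$

Consider a point whose guards are all $0$. It escapes every type II rule, because the guard there has a negative coefficient. It escapes a type I rule exactly when it escapes the underlying constraint, because the guards there have positive coefficients. So the points of $U$ with all guards $0$ are exactly the points of $U_0$. Put $U_1=U\setminus U_0$.

A point of $U_1$ has $b_g>0$ for some $g$. For each $i$ it escapes the type II rule indexed by $(i,g)$. So either that rule holds or one of its two copies equals $1$. In both cases $u_{i,g}+u_{i,g+1}\ge\frac12$. Thus every type III sum is at least $\frac12$ on $U_1$. Domination through a type III rule requires its sum to be at most $\frac14$ at both points. Hence the points of $U_1$ are isolated in $U$.

On $U_0$, every type III sum is at most $2\eta dm=\frac14$, so the first condition in (3) always holds. By Claim 1, for $x,y\in U_0$,
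$$x\to y\iff\text{some }S\in\mathcal S\text{ has }w_i(x)>w_i(y)\text{ for all }i\in S.$$
By Claim 1 and Lemmas 5(b) and 7, the stable sets of the game are therefore exactly the sets
$$V=\iota\big(U_1\cup\{y\in U_0:w(y)\in W\}\big),\qquad W\text{ stable in }(K,\mathcal S).$$
Taking $\sigma(w)=\iota(\hat w)$ proves part 1 of Theorem 3.

For part 2, add the constraints $w_1\ge\rho(t)$ and $-w_1\ge-\rho(t)$. The choice of $m$ leaves two unused guard pairs for them. Escaping these constraints is equivalent to satisfying them, so $U_0$ now projects onto the rescaled $K_t$. Any $M\ge1$ works for their type I rules, so no coefficient vector depends on $t$. Their tasks have values $\rho(t)$ and $1-\rho(t)$, and all other task values are constant. The rest of the proof is unchanged. ∎

For example, let $K=\{(3,2,1),(2,1,3),(1,3,2)\}$ and let $\mathcal S$ consist of the three pairs. This digraph is a directed triangle, so the resulting game has no stable set.

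## 5. Encoding arithmetic

### 5.1 Networks

A *network* has finitely many *cells* and *links*. A cell $q$ is a copy of a cube $[0,1]^{k_q}$, where $k_q=0$ gives a single point. A link has a source cell $p$, a target cell $q\ne p$, and a finite, possibly empty, list of strict inequalities
$$f(x,t)>g(y),$$
where $f$ and $g$ are rational affine functions. Several links may join the same two cells.

For each $t\in[0,1]$, the network defines a digraph on the disjoint union of its cells. There is an arc from $x\in p$ to $y\in q$ when all inequalities of some link from $p$ to $q$ hold.

**Lemma 8.** From a network one can compute $K$ and $\mathcal S$ as in Theorem 3 such that, for every $t$, the network's digraph is isomorphic to $(K_t,\mathcal S)$. On each cell, the isomorphism is a rational affine function of the point and $t$.

*Proof.* Map a vertex to the vector with the following coordinates:

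- first $t$, then the index of its cell, then its own coordinates padded with zeros;
- for each link, two coordinates, equal to $(2,2)$ on the source cell, $(1,1)$ on the target cell, and $(0,3)$ on all other cells;
- for each inequality $f>g$ of a link, one coordinate, equal to $f$ on the source cell, $g$ on the target cell, and $0$ elsewhere.

This map is injective. As $t$ ranges over $[0,1]$, the image of each cell is a rational polytope. Let $K$ be the union of these polytopes.

For each link, put into $\mathcal S$ the set consisting of its two coordinates and the coordinates of its inequalities. One vertex exceeds another in both of the first two coordinates exactly when it lies in the source and the other lies in the target. The remaining comparisons are then the inequalities of the link. ∎

### 5.2 Proof of Theorem 2

First remove addition and multiplication from $\varphi$. Zero and successor are first-order definable in $(\mathbb N,<)$. Introduce ternary relation symbols $\mathrm{Add}$ and $\mathrm{Mul}$. Require them to be graphs of total functions that satisfy the usual recursion equations, which determines them uniquely.

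This gives a first-order sentence $\psi$ in the relations $=,<,X,Y,\mathrm{Add},\mathrm{Mul}$. For fixed $Y$, the triples $(X,\mathrm{Add},\mathrm{Mul})$ satisfying $\psi$ over $\mathbb N$ correspond bijectively to the sets $X$ satisfying $\varphi(X,Y)$.

We build a network in successive blocks of cells. Every link stays within a block or goes to a later block. By (2), its stable sets $V$ are obtained block by block. In each block, delete the vertices dominated by the part of $V$ already chosen, and choose a stable set of what remains.

**Step 1: the integers.** Take one-dimensional cells $A,A'$, with a link in each direction given by $x/2<y<x$. Let
$$D=\{0\}\cup\{2^{-\ell}:\ell\ge0\}.$$
Taking $D$ in both cells gives a stable set of this block.

It is the only one. The points $0$ and $1$ are undominated. Suppose $2^{-\ell}$ is chosen in both cells. Then the interval $(2^{-\ell-1},2^{-\ell})$ is excluded from both. This interval contains all vertices that dominate $2^{-\ell-1}$, so $2^{-\ell-1}$ is chosen in both cells. Induction gives uniqueness.

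We declare a coordinate $y_j$ of a later cell to be an *integer coordinate* by adding a link from $A$ given by $x/2<y_j<x$. This deletes exactly the vertices with $y_j\notin D$.

Every other link below is understood to require that all integer coordinates of its source and target are positive. So a surviving vertex with an integer coordinate equal to $0$ belongs to $V$ and dominates nothing. We ignore such vertices, and we identify $2^{-\ell}$ with $\ell\in\mathbb N$.

Links can compare integer coordinates. The relation $\ell<\ell'$ is $2^{-\ell}>2^{-\ell'}$. Equality is expressed by
$$h\approx h'\quad:\Longleftrightarrow\quad h<2h'\ \text{ and }\ h'<2h.$$

A *table* of arity $k$ is a $k$-dimensional cell whose coordinates are all integer coordinates. It *holds* the subset of $\mathbb N^k$ formed by its vertices in $V$.

**Step 2: reading $t$.** Take two cells $G,G'$ with coordinates $(h,z)$, where only $h$ is an integer coordinate. Link them in both directions by
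$$(h,z)\to(h',z')\iff h\approx h'\ \text{ and }\ z<z'<z+2h.$$
Fix $h=2^{-\ell}$. Taking the multiples of $2h$ in both cells gives a stable set at this level. It is unique by the same induction as in Step 1. The point $z=0$ must be chosen. If $2kh$ is chosen in both cells, then $(2kh,2(k+1)h)$ is excluded from both, which forces $2(k+1)h$ whenever it is at most $1$.

Add a unary table for $Y$, with a link from $G$ given by
$$(h,z)\to h'\iff h\approx h'\ \text{ and }\ z<t<z+h.$$
The entry $\ell$ is deleted exactly when $2k\,2^{-\ell}<t<(2k+1)2^{-\ell}$ for some integer $k\ge0$. For non-dyadic $t\in(0,1)$, this says that $\ell\notin Y_t$. So the table holds $Y_t$.

**Step 3: guessing relations.** For each of $X$, $\mathrm{Add}$ and $\mathrm{Mul}$, take two tables of the appropriate arity. Link them in both directions by coordinatewise $\approx$. The block is a disjoint union of 2-cycles. Its stable sets let the first table hold an arbitrary relation and the second hold its complement.

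**Step 4: evaluating $\psi$.** Let $\xi_1,\dots,\xi_k$, with $k\ge1$, include all variables of $\psi$. For each subformula we construct a $k$-ary table that holds its satisfying assignments.

A new table whose incoming links all come from earlier blocks involves no choice. It holds exactly the tuples not dominated by vertices already chosen. This gives the following operations.

- *Order and equality.* Take a one-point cell with no incoming links, so its point is always in $V$. A link from it whose inequalities express $\xi_i<\xi_j$, or $\xi_i=\xi_j$, produces the negation of that formula.
- *Other atomic formulas.* From the table of a relation $Q$, take a link that equates its $l$-th coordinate with target coordinate $j_l$, for every $l$. This produces $\neg Q(\xi_{j_1},\xi_{j_2},\dots)$.
- *Connectives.* Coordinatewise equality links from the tables of $\chi$ and $\chi'$ produce $\neg(\chi\vee\chi')$. This generates all Boolean connectives.
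- *Quantifiers.* A link from the table of $\chi$ that equates all coordinates except the $j$-th produces $\neg\exists\xi_j\,\chi$.

By induction we obtain a table for $\psi$. It holds all of $\mathbb N^k$ if $\psi$ is true, and nothing if $\psi$ is false.

**Step 5: requiring $\psi$.** The last block consists of three one-point cells that form a directed triangle. Add a link from the table of $\psi$ to one of them, with only the positivity conditions. If $\psi$ is false, the triangle remains and has no stable set. If $\psi$ is true, one vertex is deleted, and the remaining arc has exactly one stable set.

Only Step 3 involves a choice. A choice extends to a stable set exactly when it satisfies $\psi$ with $Y=Y_t$, and the extension is then unique. So the stable sets of the network correspond bijectively to the sets $X$ satisfying $\varphi(X,Y_t)$.

Now apply Lemma 8 and part 2 of Theorem 3. Let $p_\ell$ be the image, under the isomorphism and then $\sigma$, of the vertex $2^{-\ell}$ in the table for $X$. ∎

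## 6. The exact complexity

We first prove the matching upper bound.

**Lemma 9.** For rational games, the existence of a stable set is a $\Sigma^1_1$ property. So is the existence of a stable set containing a given rational imputation. For each $n$, the real $n$-player games that have a stable set form an analytic set.

*Proof.* The imputations dominated by any given set form a relatively open subset of the compact set $I(v)$. Hence stable sets are closed.

Enumerate the rational open boxes as $O_0,O_1,\dots$. The closed subsets of $I(v)$ are the sets
$$F_Z=I(v)\setminus\bigcup_{k\in Z}O_k,\qquad Z\subseteq\mathbb N.$$
By compactness, $F_Z$ misses a closed polyhedron $P$ exactly when finitely many boxes $O_k$ with $k\in Z$ cover $I(v)\cap P$.

For nonempty $S\subseteq N$ and $q\in\mathbb Q^S$, call $(S,q)$ *active* if $F_Z$ meets
$$\{x:x(S)\le v(S),\ x_i\ge q_i\text{ for all }i\in S\}.$$
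Put $H_{S,q}=\{y:y_i<q_i\text{ for all }i\in S\}$. An imputation is dominated by a point of $F_Z$ exactly when it lies in $H_{S,q}$ for some active $(S,q)$. By compactness again, $F_Z$ is stable if and only if both of the following hold.

1. For every active $(S,q)$ and rational $\varepsilon>0$, the set $F_Z$ misses $\{y:y_i\le q_i-\varepsilon\text{ for all }i\in S\}$.
2. For every rational closed box $P$ missed by $F_Z$, finitely many sets $H_{S,q}$ with $(S,q)$ active cover $I(v)\cap P$.

These conditions are built from statements "$k\in Z$" and finite covering statements, using quantifiers over countable sets. Each covering statement is a first-order statement of linear real arithmetic in the values $v(S)$. By quantifier elimination, it is decidable for rational $v$ and defines a Borel set of real $v$.

So "$F_Z$ is stable" is arithmetical in $Z$ and a code for a rational game, and it is Borel in $(v,Z)$ for real games. Membership of a rational imputation in $F_Z$ is also arithmetical. Quantifying existentially over $Z$ proves the lemma. ∎

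**Proof of Theorem 1.** Lemma 9 gives the upper bounds. For the lower bounds we use two standard facts.

- Some set $P=\{e:\exists X\,\varphi_0(X,e)\}$, with $\varphi_0$ arithmetical, is $\Sigma^1_1$-complete [15, Chapter 16].
- The set $\mathrm{IF}\subseteq2^{\mathbb N}$ of codes of trees on $\mathbb N$ that have an infinite branch is complete analytic under continuous reductions [8, Section 27.A]. It has the form $\{Z:\exists X\,\varphi_1(X,Z)\}$ with $\varphi_1$ arithmetical.

Apply Theorem 2 to the formula
$$\Big(1\notin Y\wedge\exists e\,\big[\min Y=e+2\wedge\varphi_0(X,e)\big]\Big)\ \vee\ \Big(1\in Y\wedge\varphi_1\big(X,\{\ell:3\ell+3\in Y\}\big)\Big).$$
Let $(v_t)$ be the resulting family and $n_0$ its number of players.

For $t=2^{-e}/3$ we have $\min Y_t=e+2$. So $v_t$ has a stable set exactly when $e\in P$. The table of $v_t$ is computable from $e$ by (1). This proves part 1 for $n_0$.

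For $Z\subseteq\mathbb N$ with indicator sequence $z_0,z_1,\dots$, let $t(Z)$ have binary expansion $0.10z_0\,10z_1\,10z_2\dots$. This number is non-dyadic, and $v_{t(Z)}$ has a stable set exactly when $Z\in\mathrm{IF}$. The map $Z\mapsto v_{t(Z)}$ is continuous by (1). This proves part 2 for $n_0$.

Padding extends both parts to every $n\ge n_0$. ∎

**Proof of Corollary 4.** Apply Theorem 2 with $t=1/3$ and a formula that does not mention $Y$. In each case $X$ is computable from the set of rational points of $V_X$.

(a) Let $\varphi$ say that $X$ is the halting set.

(b) Some computable tree on $\mathbb N$ has an infinite branch but no hyperarithmetical one, by a theorem of Kleene [9]; see also [15, Chapter 16]. Let $\varphi$ say that $X$ codes an infinite branch of this tree.

(c) Let $\varphi$ say that $X$ has exactly one even element $2e$, and that $\varphi_0(\{\ell:2\ell+1\in X\},e)$ holds. Then $p_{2e}$ lies in some stable set exactly when $e\in P$. Lemma 9 gives the upper bound.

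(d) Let $\varphi$ be a Rosser sentence for ZFC. The proof of Theorem 2 shows, within ZFC, that the computed game has a stable set if and only if this sentence holds. ∎

## 7. Scope of the results

**Overlapping outcomes.** In the model of [20], an outcome is a list of partial coalitions, each of which divides its value among its own contributors. Say that one outcome dominates another if all members of some nonempty $S$ earn more in it, and $S$ can secure at least those earnings using only its own resources. This corresponds to conservative arbitration. The lower bounds hold in this model too, for three reasons.

- Such an $S$ earns at most $v(S)$, and a task $T$ can secure any nonnegative earnings that total at most $\pi_T$. So Lemma 6 still holds.
- Every point of $\iota(B)$ is the payoff vector of an outcome, obtained from a perfect matching of pair tasks.
- To dominate a payoff vector $y\notin\iota(B)$, the proof of Lemma 7 uses only $y\ge0$ and $y(N)\le v(N)$.

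By Lemma 5, the stable sets of outcomes in our games are therefore exactly the preimages of the stable sets of imputations.

**Other classes.** Totally balanced games are market games [18], and nonnegative ones are flow games [7]. So the lower bounds hold for both classes, as well as for linear production games. By contrast, the core of a game is a polytope, and it lies in every stable set [4].

**What remains open here.** The number $n_0$ is computable from the construction but very large, and I have not tried to reduce it. The proof does not cover constant-sum games, generic games, or the edge-weighted graph games used as the running example in [3]. See Lucas [10] for a survey of existence results in special classes.
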